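# Convergence of the Ricci flow beyond PIC1, and pointwise pinching below 1/4 in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle proved that the normalized Ricci flow takes every closed PIC1 manifold to a spherical space form. In every dimension $n\ge5$ we prove the same conclusion under a strictly weaker hypothesis, which is still pointwise and scale invariant and which allows negative isotropic curvature. As an application, in odd dimensions the differentiable sphere theorem holds for a pointwise pinching constant strictly below $1/4$. We also lower the best known constant in Yau's sectional–scalar pinching problem.

## 1. Introduction

Manifolds are connected. For an algebraic curvature tensor $R$ on $\mathbb R^n$, $n\ge4$, and an orthonormal four-frame, put
$$Z_\lambda=R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}.$$
The tensor is *PIC* if $Z_1>0$ for all frames. It is *PIC1* if $Z_\lambda>0$ for all frames and all $\lambda\in[0,1]$, and *weakly PIC1* if $Z_\lambda\ge 0$ for all of these. Hamilton's ODE is $\dot R=Q(R)=R^2+R^\#$, where
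$$(R^2)_{ijkl}=R_{ijpq}R_{klpq},\qquad R^\#_{ijkl}=2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
We say that a closed manifold $(M,g_0)$ *becomes round* if its normalized Ricci flow exists for all time and converges to a metric of constant positive curvature.

### Previous results

**Theorem (Brendle [B1]).** *Every closed PIC1 manifold becomes round.*

This contains the theorems of Böhm–Wilking [BW] and Brendle–Schoen [BS]. PIC1 is described in [DLSST] as the current state of the art for sphere theorems of this type. The closest other results are the following.

* Ricci flow with surgery has been developed for PIC manifolds by Brendle [B2] for $n\ge12$, and recently by Brendle–Tsiamis [BT] for all $n\geq5$. This requires $Z_1>0$.
* Abresch–Meyer [AM] and Petersen–Tao [PT] go below $1/4$-pinching, but assume *global* pinching. The results of Bamler–Cabezas-Rivas–Wilking [BCW] on almost nonnegative curvature assume a lower volume bound.
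* Ge [G] proved that $(M,g_0)$ becomes round if $\sec_{\min}>\mathrm{scal}/(n^2-n+12)$ pointwise. He also showed that no smaller constant implies $Z_1\ge0$.

### New results

Call a compact set $\mathcal K$ of algebraic curvature tensors *regular* if the following two conditions hold.

* **(R1)** There is $\delta>0$ such that $Z_\lambda\ge\delta(1-\lambda)^2$ for all $R\in\mathcal K$, all frames and all $\lambda\in[0,1]$.
* **(R2)** If $R\in\mathcal K$ and $Z_1=0$ on a frame, then $R^\#(v,\bar v)>0$ for $v=(e_1+ie_2)\wedge(e_3+ie_4)$.

**Theorem 1.** *For every regular set $\mathcal K$ there is $\varepsilon>0$ with the following property. Let $(M^n,g_0)$ be closed. Suppose that at each point some positive multiple of the curvature tensor, written in some orthonormal basis, lies within distance $\varepsilon$ of $\mathcal K$. Then $(M,g_0)$ becomes round.*

Every compact set of PIC1 tensors is regular, so Theorem 1 contains Brendle's theorem. The multiple may vary arbitrarily from point to point, and $\varepsilon$ depends only on $\mathcal K$. No bound on diameter, volume or derivatives of curvature is assumed.

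**Corollary 2.** *For $n\ge5$ and $\delta>0$ there is $\varepsilon(n,\delta)>0$ such that a closed $n$-manifold with $\mathrm{scal}>0$ becomes round if, at every point,*

1. *$Z_\lambda\ge\big(\delta(1-\lambda)^2-\varepsilon\big)\,\mathrm{scal}$ for all orthonormal four-frames and all $\lambda\in[0,1]$;*
2. *$Z_1(e_1,e_2,e_3,e_4)+Z_1(e_1,e_2,e_5,e_6)\ge\delta\,\mathrm{scal}$ for all orthonormal six-frames.*

The second condition is void for $n=5$. Every closed PIC1 manifold satisfies both conditions for some $\delta$.

**Corollary 3.** *For every odd $n\ge5$ there is $\varepsilon(n)>0$ such that a closed $n$-manifold with*
$$\sec_{\min}(p)\ge\big(\tfrac14-\varepsilon(n)\big)\sec_{\max}(p)>0\quad\text{at every point }p$$
*becomes round. In particular, it is diffeomorphic to a spherical space form.*

**Corollary 4.** *For every $n\ge5$ there is $\varepsilon(n)>0$ such that a closed $n$-manifold with*
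$$\sec_{\min}(p)\ge\Big(\frac1{n^2-n+12}-\varepsilon(n)\Big)\mathrm{scal}(p)>0\quad\text{at every point }p$$
*becomes round.*

Section 6.4 gives metrics that satisfy these hypotheses and are not PIC.

Neither regularity condition can be dropped. The space $\mathbb{CP}^{n/2}$ satisfies (R1), while $S^{n-1}\times S^1$ is weakly PIC1 and satisfies (R2). The first example also shows that Corollary 3 fails in even dimensions. For $n=4$, Lemma 10 shows that regular sets consist of PIC1 tensors, so nothing new is claimed there. We do not compute the constants $\varepsilon$.

### Method

We build invariant convex cones that contain a neighbourhood of $\mathcal K$. We use the linear transformation and the pinching scheme of [BW], the extra dimension of [BS, B1], and Wilking's form of the second variation argument [W]. A term $(1-\lambda^2)(\mathrm{Ric}_{11}+\mathrm{Ric}_{22})$ appears in [B2, §4], where it enlarges the PIC1 cone. We use it with the opposite sign. This forces Ricci pinching of order $c$, while $\mathcal K$ violates the resulting condition only to order $c^2$. We repair the violation with a concave function that measures how much of $\mathcal K$ a tensor contains.

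## 2. Preliminaries

The product $\langle\cdot,\cdot\rangle$ is complex bilinear and $|\cdot|$ is the Hermitian norm. Let $\mathbb C^{n+1}=\mathbb C^n\oplus\mathbb Ce_0$. Identify $\Lambda^2\mathbb C^{n+1}$ with $\mathfrak{so}(n+1,\mathbb C)$ by $(a\wedge b)x=\langle b,x\rangle a-\langle a,x\rangle b$, with $|e_i\wedge e_j|=1$. Write its elements as
$$u=v+\zeta\wedge e_0,\qquad v\in\Lambda^2\mathbb C^n,\quad \zeta\in\mathbb C^n.$$
For $x\in\mathbb C^n$ we have
$$[e_0\wedge x,u]=x\wedge\zeta+(vx)\wedge e_0.\tag{1}$$
A curvature tensor $S$ and a symmetric form $k$ on $\mathbb R^n$ define Hermitian forms in $u$, namely $S(v):=S(v,\bar v)$ and $k(\zeta):=k(\zeta,\bar\zeta)$. The curvature tensor $I$ of the unit sphere gives $|v|^2$.

Let $\mathcal O$ be the set of nonzero decomposable $u$ whose plane is totally isotropic. It is a complex manifold with tangent spaces $T_u=[\mathfrak{so}(n+1,\mathbb C),u]$, and $\mathbb R_+\times SO(n+1)$ acts transitively on it. Let $\mathcal O_1=\{u\in\mathcal O:|v|=1\}$. Every such plane meets $\mathbb C^n$, so $\mathcal O_1$ consists of the elements
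$$u=z\wedge(w+te_0),\qquad z=\frac{e_1+ie_2}{\sqrt2},\quad w=\frac{e_3+i\lambda e_4}{\sqrt{1+\lambda^2}},\quad t^2=-\langle w,w\rangle,\tag{2}$$
where $\lambda\in[0,1]$ and the frame is orthonormal in $\mathbb R^n$. In particular $\mathcal O_1$ is compact. For such $u$,
$$v=z\wedge w,\qquad\zeta=tz,\qquad\Psi:=|\zeta|^2=\frac{1-\lambda^2}{1+\lambda^2},\qquad S(v)=\frac{Z_\lambda(S)}{2(1+\lambda^2)}.$$
Note that $1-\lambda\le\Psi\le2(1-\lambda)$.

Put $H_\xi=|\langle\xi,\cdot\rangle|^2$. Define a real bilinear pairing $B=B_u$ of Hermitian forms by
$$B(H,H_\xi)=H([\xi,u]).$$
Since $B(H_\xi,H_{\xi'})=|\langle u,[\xi,\xi']\rangle|^2$, the pairing is symmetric. It therefore depends only on the restrictions of both forms to $T_u$, and
$$B(H,H')\ge0\quad\text{if }H\ge0\text{ and }H'\ge0\text{ on }T_u.\tag{3}$$
Let $(S*k)_{ij}=S_{ipjq}k_{pq}$, and let $\owedge$ be the Kulkarni–Nomizu product. Diagonalizing $S$ and $k$, and using (1), gives
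$$B(S,S)=S^\#(v),\qquad B(S,k)=(S*k)(\zeta),\qquad B(k,k)=(k\owedge k)(v).\tag{4}$$
The first identity does not need the Bianchi identity. We also have $B(S,I)=(\mathrm{Ric}\owedge\mathrm{id})(v)-2S(v)$ by [BW, Lemma 2.1].

Let $\mathcal LP$ denote the Levi form on $T_u$ of a real function $P$ on $\mathcal O$. The Levi form of a Hermitian form is its restriction to $T_u$.

**Lemma 5.** *Let $P\ge0$ on $\mathcal O$. Then $\mathcal LP\ge-C\sqrt{P(u)}\,|\cdot|^2$ at each $u\in\mathcal O_1$, where $C$ depends only on $n$ and on a $C^4$ bound for $P$ in a fixed neighbourhood of $\mathcal O_1$.*

*Proof.* By homogeneity, each unit vector of $T_u$ equals $[\xi,u]$ with $|\xi|\le C$. Average $P(\mathrm{Ad}_{\exp t\xi}u)$ over a small circle $|t|=a$. This gives $0\le P(u)+a^2\mathcal LP([\xi,u])+Ca^4$. Take $a$ to be a small fixed multiple of $P(u)^{1/4}$, or let $a\to0$ if $P(u)=0$. ∎

Fix a nonempty regular set $\mathcal K$. Its elements have positive scalar curvature, and we normalize them to have $\mathrm{scal}=1$. If a convex combination of them vanishes at $u\in\mathcal O_1$, then so does each summand, and each summand is nonnegative on $T_u$. By (3) and (4), regularity therefore passes to convex hulls. So we may assume that $\mathcal K$ is **convex and $O(n)$-invariant**. After changing $\delta$, we have
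$$R_0(v)\ge\delta\Psi^2\qquad(R_0\in\mathcal K,\ u\in\mathcal O_1).\tag{5}$$

**Lemma 6.** *There are $\gamma,\varepsilon_0>0$ with the following property. Let $R_0\in\mathcal K$ and $u\in\mathcal O_1$ satisfy $R_0(v)\le\varepsilon_0$. Let $H\ge0$ be a Hermitian form on $T_u$ with $H\ge R_0-\varepsilon_0|\cdot|^2$. Then $B(H,H)\ge\gamma$.*

*Proof.* By compactness, (5) and (R2), there is $\gamma>0$ such that $R_0^\#(v)\ge2\gamma$ once $\varepsilon_0$ is small.

Regard forms on $T_u$ as operators. By Lemma 5, $H_0=R_0|_{T_u}+C\sqrt{\varepsilon_0}$ satisfies $0\le H_0\le H+\varepsilon_1$, where $\varepsilon_1=\varepsilon_0+C\sqrt{\varepsilon_0}$. Put $A=H^{1/2}(H+\varepsilon_1)^{-1/2}$. Then
$$0\le AH_0A\le H,\qquad(1-A)H_0(1-A)\le\big((H+\varepsilon_1)^{1/2}-H^{1/2}\big)^2\le\varepsilon_1.$$
Since $H_0$ is bounded, it follows that $|AH_0A-H_0|\le C\sqrt{\varepsilon_1}$. By (3),
$$B(H,H)\ge B(AH_0A,AH_0A)\ge R_0^\#(v)-C\sqrt{\varepsilon_1}\ge\gamma$$
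for small $\varepsilon_0$. ∎

## 3. The cones

From now on $C$ denotes positive constants that depend only on $n$ and $\mathcal K$. We use one such constant $\Theta$, fixed in Lemma 8, and two parameters $\eta,c\in(0,\frac12)$. We choose $\eta$ small first, and then $c$ small depending on $\eta$.

Let $\ell(S)=S+c^2\,\mathrm{Ric}(S)\owedge\mathrm{id}$. The Böhm–Wilking formula [BW, Theorem 2], with $a=b=c^2$ and in the normalization of [B1], gives
$$Q_c(S):=\ell^{-1}Q(\ell S)=Q(S)+2c^2\,\mathrm{Ric}\owedge\mathrm{Ric}+O(c^4|S|^2).\tag{6}$$
Here and below $\mathrm{Ric}=\mathrm{Ric}(S)$.

For $\tau\in[0,1]$ define the following functions on $\mathcal O$:
$$X_S=S(v)-c\,\mathrm{Ric}(\zeta),\qquad\psi=\eta c^3\Big(|v|^2+\frac{\tau|v|^4}{c|v|^2+|\zeta|^2}\Big),\qquad G_S=X_S+\mathrm{scal}(S)\,\psi.$$

**Definition.** $\mathcal C_\tau$ is the set of $S$ for which there are $Y\in\mathbb R_{\ge0}\mathcal K$ and $y\ge0$ such that
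$$N:=\mathrm{scal}(Y)-c^{-3/2}y\ge0$$
and such that, on $\mathcal O$,
$$F:=G_S+\tau\Theta c^2N|v|^2\ge0,\qquad P:=G_S+y|v|^2-Y(v)\ge0.$$
We call $(Y,y)$ a *witness* for $S$, and write $s=\mathrm{scal}(Y)$.

The inequalities are linear in $(S,Y,y)$, so $\mathcal C_\tau$ is a convex $O(n)$-invariant cone.

**Lemma 7.** *Let $c$ be small and let $S\in\mathcal C_\tau$. Put $\sigma=(\eta c^3+\tau\eta c^2)\mathrm{scal}(S)+\tau\Theta c^2N$ and $\tilde S=S+\sigma I$.*

* *(a) We have $0\le s\le2\,\mathrm{scal}(S)$ and $\mathrm{Ric}\ge\frac c2\mathrm{scal}(S)$.*
* *(b) We have $\tilde S(v)\ge c\,\mathrm{Ric}(\zeta)\ge0$ on $\mathcal O$.*
* *(c) In any orthonormal basis, $|S_{ijij}|$ and $|\tilde S_{ijij}|$ are at most $2\mathrm{Ric}_{ii}$. In particular $|S|\le C\,\mathrm{scal}(S)$.*
* *(d) The cones $\mathcal C_\tau$ are closed, increase with $\tau$, and contain $I$ in their interior. If $0\le\tau'\le\tau$, then $S+(\tau-\tau')\mathrm{scal}(S)I\in\mathcal C_{\tau'}$.*

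*Proof.* Average $P\ge0$ over an $O(n)$-orbit in $\mathcal O_1$ and use $y\le c^{3/2}s$. This gives $(1+O(c))\,\mathrm{scal}(S)\ge(1-O(c^{3/2}))s$. Hence $0\le s\le2\,\mathrm{scal}(S)$ and $0\le\sigma\le Cc^2\mathrm{scal}(S)$.

The inequality $F\ge0$ now gives $\tilde S(v)\ge c\,\mathrm{Ric}(\zeta)$. Take $\lambda=0$ and average over $e_1,e_2\perp e_3$ to get
$$\mathrm{Ric}_{33}+(n-1)\sigma\ge c\,(\mathrm{scal}(S)-\mathrm{Ric}_{33}).$$
This proves (a) and (b).

By (b), $\tilde S_{ijij}+\tilde S_{ikik}\ge0$ for distinct $i,j,k$. Since $n\ge4$, this implies $|\tilde S_{ijij}|\le\mathrm{Ric}(\tilde S)_{ii}$, and (c) follows.

Witnesses are bounded in terms of $S$, so $\mathcal C_\tau$ is closed. Monotonicity in $\tau$ is clear. The rest of (d) follows from $G_I\ge\frac12|v|^2$, because replacing $\tau$ by $\tau'$ lowers $F$ and $P$ by at most $Cc^2(\tau-\tau')\mathrm{scal}(S)|v|^2$. ∎

**Lemma 8.** *There is $\Theta=\Theta(n,\mathcal K)$ such that, for small $c$, $\mathrm{dist}(R,\mathcal K)\le c^2$ implies $\ell^{-1}R\in\mathcal C_1$.*

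*Proof.* We have $S=\ell^{-1}R=R_0+O(c^2)$ with $R_0\in\mathcal K$. By (5), on $\mathcal O_1$,
$$G_S\ge R_0(v)-Cc\Psi-Cc^2\ge\tfrac12R_0(v)-C_1c^2,$$
where $C_1=C_1(n,\mathcal K)$. Take $Y=\frac12R_0$ and $y=C_1c^2$. Then $N\ge\frac14$ for small $c$, so $\Theta=4C_1$ works. ∎

## 4. Transversal invariance

**Proposition 9.** *For suitable $\eta$ and $c$, the following holds for all $\tau\in[0,1]$ and all $S\in\mathcal C_\tau$. The tensor $Q_c(S)-c^4\mathrm{scal}(S)^2I$ lies in the tangent cone of $\mathcal C_\tau$ at $S$.*

*Proof.* We may assume $\mathrm{scal}(S)=1$. Choose a witness $(Y,y)$. We move $S$ with velocity $\dot S=Q_c(S)$, and we move the witness as follows.

* If $N=0$, then $(0,0)$ is also a witness. We use it and keep it fixed. In this case $P=F$.
* If $N>0$, write $Y=sR_0$ with $R_0\in\mathcal K$, and set
$$\dot Y=-c^{-3/4}Y,\qquad\dot y=\Lambda(c^2+c^{3/4}s).$$
The constant $\Lambda=\Lambda(n,\mathcal K)$ is fixed in Step 2.

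We will show that
$$\dot F\ge\frac{\eta c^3}{4n}\ \text{ at zeros of }F\text{ in }\mathcal O_1,\qquad\dot P\ge\frac{\eta c^3}{4n}\ \text{ at zeros of }P\text{ in }\mathcal O_1.\tag{7}$$
Subtracting $c^4I$ from $\dot S$ changes these derivatives by $O(c^4)$, so they remain positive. Since $\mathcal O_1$ is compact, all the defining inequalities then persist along a short line segment in this direction. Thus (7) proves the proposition.

**Step 1: two estimates at an arbitrary $u\in\mathcal O_1$.** Use the notation (2), and put $X=X_S$ and
$$\rho=\mathrm{Ric}(z,\bar z),\quad\rho'=\mathrm{Ric}(w,\bar w),\quad\beta=\mathrm{Ric}(w,\bar z),\quad r=\rho+\rho',$$
$$\chi=\frac c{c+\Psi},\qquad\mu=\psi(u)=\eta c^2(c+\tau\chi).$$
Then $c\le r\le2$ and $\eta c^3\le\mu\le3\eta c^2\chi$.

By (4),
$$B(X,X)=S^\#(v)-2c(S*\mathrm{Ric})(\zeta)+c^2(\mathrm{Ric}\owedge\mathrm{Ric})(v).$$
We also have the standard identities
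$$S^2(v)=2|Sv|^2,\qquad(\mathrm{Ric}\owedge\mathrm{Ric})(v)=2(\rho\rho'-|\beta|^2)\ge0,$$
$$\mathrm{Ric}(Q(S))=2\,S*\mathrm{Ric},\qquad\mathrm{Ric}(\mathrm{Ric}\owedge\mathrm{Ric})=2(\mathrm{Ric}-\mathrm{Ric}^2).$$
Moreover $\mathrm{scal}(\dot S)=2|\mathrm{Ric}|^2+O(c^2)\ge1/n$. Therefore (6) gives
$$G_{\dot S}(u)\ge B(X,X)+2|Sv|^2+2c^2(\rho\rho'-|\beta|^2)-4c^3\rho+\frac\mu n-Cc^4.\tag{8}$$

Next, for a constant $m\in[0,1]$, regard $\varphi=\psi+m|v|^2$ as a function of $a=|v|^2$ and $b=|\zeta|^2$. At $u$ we have
$$0\le\varphi_a\le m+2\mu,\qquad\varphi_b=-\tau\eta c\chi^2,\qquad\mathrm{Hess}\,\varphi=2\tau\eta\chi^3(db-\Psi\,da)^2.$$
Hence
$$\mathcal L\varphi\le E_m:=\varphi_aI+2\tau\eta\chi^3H_\xi,\qquad\text{where }\xi=\bar\zeta\wedge e_0-\Psi\bar v.$$
The form $E_m$ is nonnegative and $|E_m|\le C$.

By (1) and the identity $[\bar v,v]=z\wedge\bar z+w\wedge\bar w$, the $\Lambda^2\mathbb C^n$ component of $[\xi,u]$ is $-\Psi\,w\wedge\bar w$. This is a multiple of $e_3\wedge e_4$ of norm at most $\Psi$. So Lemma 7 gives
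$$B(S,H_\xi)\le C\Psi^2r,\qquad B(I,H_\xi)\le\Psi^2,\qquad B(S,I)=r-2S(v)\le r+2\sigma\le Cr.$$
Also $B(H_\xi,H_\xi)=0$, $\chi\Psi\le c$ and $X\le S$. We conclude that
$$B(X,E_m)\le C(m+\mu)r,\qquad B(E_m,E_m)\le C(m+\mu)^2.\tag{9}$$

**Step 2: zeros of $P$ when $N>0$.** Let $P(u)=0$ and put $d=R_0(v)$. We have $\mathcal LP\ge0$, and Lemma 5 applies to $R_0$. Hence $X+E\ge0$ on $T_u$, where $E=E_y+Cs\sqrt d\,|\cdot|^2$. By (3) and (9),
$$B(X,X)\ge-2B(X,E)-B(E,E)\ge-C(c^2+y+s\sqrt d).$$
Using (8) and $y\le c^{3/2}s$, we get
$$\dot P\ge\dot y+c^{-3/4}sd-C(c^2+y+s\sqrt d)\ge\dot y-C_2(c^2+c^{3/4}s),$$
where $C_2$ is independent of $\Lambda$. Set $\Lambda=C_2+1$. Then $\dot P\ge c^2$, as required.

In the remaining steps $u\in\mathcal O_1$ is a zero of $F$, and $m=\tau\Theta c^2N\le Cc^2$.

**Step 3: we have $\Psi>0$ and $\rho\ge\chi r^2/C$.** In this step $Z_\lambda$ refers to $\tilde S$ and to the frame in (2). For $a>0$, apply Lemma 7(b) to the elements of $\mathcal O$ whose $\Lambda^2\mathbb C^n$ components are
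$$(e_3+ie_4)\wedge\big((e_1+ie_2)\pm a(e_1-ie_2)\big).$$
Averaging over the sign gives $Z_1+a^2Z_{-1}\ge4ca(\mathrm{Ric}_{33}+\mathrm{Ric}_{44})$. Since $a$ is arbitrary,
$$Z_1Z_{-1}\ge4c^2\rho'^2>0.\tag{10}$$
By Lemma 7(b) and (c), $0\le Z_{-1}\le Z_1+Z_{-1}\le C\rho$.

The equation $F(u)=0$ says that $\tilde S(v)=c\rho\Psi+\tau\eta c^2(1-\chi)$. The Hermitian form $x\mapsto\tilde S(z\wedge x)$ is nonnegative on $\mathrm{span}_{\mathbb C}(e_3,e_4)$. Therefore
$$Z_1\le2Z_\lambda+2(1-\lambda)^2(\tilde S_{1414}+\tilde S_{2424})\le C\big(c\rho\Psi+c^2(1-\chi)+\rho\Psi^2\big).$$
If $\Psi=0$, the right side vanishes, contradicting (10). So $\Psi>0$.

Inserting both upper bounds in (10) gives $\rho'^2\le C(\rho^2/\chi^2+\rho)$. Hence $r^2\le C\big((\rho/\chi)^2+\rho/\chi\big)$. Since $r\le2$, this implies $\rho/\chi\ge r^2/C$.

**Step 4: the first and second variation of $F$.** The function $F$ has a minimum at $u$. Its complex derivative in the direction (1) therefore vanishes:
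$$S(x\wedge\zeta,\bar v)-c\,\mathrm{Ric}(vx,\bar\zeta)+\varphi_a\langle x\wedge\zeta,\bar v\rangle+\varphi_b\langle vx,\bar\zeta\rangle=0.$$
Take $x=\bar w$ and $x=\bar z$, for which $vx=z$ and $vx=-w$ respectively. Dividing by $|\zeta|\ne0$ gives
$$c\max(\rho,|\beta|)\le|Sv|+Cc^2+\tau\eta c\chi^2.$$
Thus $c^2(\rho^2+|\beta|^2)\le6|Sv|^2+6\eta\mu+Cc^4$, and so
$$2|Sv|^2+2c^2(\rho\rho'-|\beta|^2)\ge\tfrac13c^2\rho r-2\eta\mu-Cc^4.$$
Furthermore $4c^3\rho\le\frac16c^2\rho r+24c^4$, and Step 3 gives $c^2\rho r\ge\mu r^3/(C\eta)$.

Put $H=X+E_m$, so that $H\ge\mathcal LF\ge0$ on $T_u$. Combining the preceding estimates with (8) and (9) gives
$$G_{\dot S}(u)\ge B(H,H)+\mu\Big(\frac1n-2\eta-Cr+\frac{r^3}{C\eta}\Big)-Cm-Cc^4.$$
Now fix $\eta$ so small that the bracket is at least $1/(2n)$ for all $r\ge0$. Since $\mu\ge\eta c^3$, for small $c$ we obtain
$$G_{\dot S}(u)\ge B(H,H)+\frac\mu{4n}-C\tau c^2N,\qquad B(H,H)\ge0.\tag{11}$$
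If $N=0$, this proves (7).

**Step 5: zeros of $F$ when $N>0$.** Our choice of velocities gives $\dot N\ge-C(c^{-3/4}s+c^{1/2})$. Since $N\le s$, (11) yields
$$\dot F\ge B(H,H)+\frac\mu{4n}-C\tau(c^{5/4}s+c^{5/2}).\tag{12}$$
Because $F(u)=0$, we have $0\le P(u)=y-m-sR_0(v)$. Hence
$$P(u)\le y,\qquad m\le y,\qquad R_0(v)\le y/s\le c^{3/2}.$$
By (5), $\Psi\le Cc^{3/4}$. So $\chi\ge c^{1/4}/C$, and
$$\mu\ge\eta c^3+\tau\eta c^{9/4}/C.\tag{13}$$

Suppose that $s\ge c^{5/4}$. The function $P$ is bounded in $C^4$ near $\mathcal O_1$, uniformly in $c$. Indeed, its only nonquadratic term is
$$\tau\eta c^2\,\frac{|v|^4}{|v|^2+|\zeta/\sqrt c|^2},$$
whose derivatives of order $j$ are $O(c^{2-j/2})$. Since $F=P+Y-(y-m)|v|^2$, Lemma 5 gives
$$H\ge\mathcal LF\ge sR_0-C\sqrt y\,|\cdot|^2\quad\text{on }T_u.$$
Here $\sqrt y/s\le c^{3/4}s^{-1/2}\le c^{1/8}$. For small $c$, Lemma 6 applies to $H/s$ and gives $B(H,H)\ge\gamma s^2$. Consequently
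$$B(H,H)-C\tau c^{5/4}s\ge-C\tau c^{5/2}.$$
If $s<c^{5/4}$, the same inequality holds because $B(H,H)\ge0$.

Together with (12) and (13), this gives
$$\dot F\ge\frac{\eta c^3}{4n}+\tau\Big(\frac{\eta c^{9/4}}C-Cc^{5/2}\Big)\ge\frac{\eta c^3}{4n}$$
for small $c$. This proves (7). ∎

## 5. Proof of Theorem 1

Fix $\eta$ and $c$ as above. By Lemma 8, for small $\varepsilon$ the initial metric has $\mathrm{scal}>0$ and satisfies $\ell^{-1}R\in\mathcal C_1$ at every point. Choose $h>0$ such that $\ell^{-1}R+hI\in\mathcal C_0$ everywhere at time $0$. For a large integer $k$, put $\tau_j=1-j/k$, $h_j=2^jh$, and
$$\mathcal F=\mathcal C_1\cap\bigcap_{j=1}^k\{S:S+h_jI\in\mathcal C_{\tau_j}\}.$$

We claim that $\mathcal F$ is invariant under $\dot S=Q_c(S)$. All the sets in this intersection contain $I$ in their interior, so it suffices to check each tangent cone separately. For $\mathcal C_1$ this is Proposition 9.

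Suppose that $S\in\mathcal F$ and $S'=S+h_jI\in\partial\mathcal C_{\tau_j}$. We have $S+h_{j-1}I\in\mathcal C_{\tau_{j-1}}$, so Lemma 7(d) forces $h_j\le h_{j-1}+\mathrm{scal}(S')/k$. Thus $h_j\le2\,\mathrm{scal}(S')/k$, and
$$|Q_c(S)-Q_c(S')|\le C\,\mathrm{scal}(S')^2/k.$$
For large $k$ it follows that $Q_c(S)-Q_c(S')+c^4\mathrm{scal}(S')^2I\in\mathcal C_0\subset\mathcal C_{\tau_j}$. By Proposition 9, $Q_c(S)$ lies in the tangent cone of $\mathcal C_{\tau_j}$ at $S'$. This proves the claim.

By Hamilton's maximum principle [H1], the unnormalized Ricci flow satisfies $\ell^{-1}R+h_kI\in\mathcal C_0$ as long as it exists. It becomes singular in finite time because $\mathrm{scal}>0$. By Perelman's noncollapsing theorem [P] and Hamilton's compactness theorem [H2], rescalings at suitable points and times $t_i$ converge smoothly to a complete, nonflat ancient solution with bounded curvature.

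On this limit $S=\ell^{-1}R\in\mathcal C_0$. By Lemma 7, on $\mathcal O_1$ we have
$$R(v)=S(v)+c^2(\mathrm{Ric}\owedge\mathrm{id})(v)\ge(1-\eta)c^3\,\mathrm{scal}(S).$$
Hence $R-\varepsilon'\mathrm{scal}(R)I$ is weakly PIC1 for some small $\varepsilon'>0$.

A complete manifold with this property is flat or compact [DLSST, Main Theorem]. (For our ancient limit one can instead combine [BCW, Lemma 4.2], which gives nonnegative complex sectional curvature, with [LT].) So the limit is compact. Its scalar curvature is positive by the strong maximum principle, and therefore it is PIC1.

By smooth convergence, $(M,g(t_i))$ is PIC1 for large $i$. Brendle's theorem applied to $g(t_i)$ completes the proof. ∎

## 6. Proofs of the corollaries

Given a frame, put $z_1=e_1+ie_2$, $z_2=e_3+ie_4$ and $v=z_1\wedge z_2$. Let $W=\mathrm{span}_{\mathbb C}(z_1,z_2)$, $V=\mathrm{span}_{\mathbb R}(e_1,\dots,e_4)$ and $U=V^\perp\subset\mathbb R^n$.

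**Lemma 10.** *Let $R$ be weakly PIC1 with $R(v)=0$. For $p,q\ge5$ put $\Gamma^{ab}_{pq}=R(z_a,e_p,\bar z_b,e_q)$. Then*
$$\tfrac12R^\#(v)=\sum_{p,q\ge5}\big(\Gamma^{11}_{pq}\Gamma^{22}_{pq}-\Gamma^{12}_{pq}\Gamma^{21}_{pq}\big)\ge0.\tag{14}$$
*If $n\ge5$ and $R^\#(v)=0$, then $R(z\wedge x)=0$ for some nonzero $z\in W$ and $x\in U_{\mathbb C}$.*

*Proof.* (Compare [BS] for (14).) The form $R$ is nonnegative on
$$T=[\mathfrak{so}(n,\mathbb C),v]=\mathbb Cv\oplus\mathbb C\omega\oplus(W\wedge U_{\mathbb C}),\qquad\omega=e_1\wedge e_2+e_3\wedge e_4.$$
Write $R|_T=\sum_jH_{\xi_j}$ with $\xi_j\in\bar T$. Since $R(v)=0$, we have $\langle\xi_j,v\rangle=0$. Thus $\xi_j=a_j\omega+\xi_j'$ with $\xi'_j\in\bar W\wedge U_{\mathbb C}$. Because $[\omega,v]\in\mathbb Cv$,
$$R^\#(v)=\sum_{i,j}|\langle v,[\xi_i',\xi_j']\rangle|^2.$$
So $R^\#(v)$ is nonnegative, and it does not change when $R$ is replaced by its compression to $V\wedge U$. This gives (14).

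If $R^\#(v)=0$, the $\xi_j'$ span an isotropic subspace for the symplectic form $\langle v,[\cdot,\cdot]\rangle$ on $\bar W\wedge U_{\mathbb C}$. Hence the kernel of $R$ on $W\wedge U_{\mathbb C}$ has dimension at least $n-4$. Its projectivization meets the Segre variety $\mathbb P^1\times\mathbb P^{n-5}\subset\mathbb P^{2n-9}$, because $(n-5)+(n-4)=2n-9$. ∎

In each corollary, the suitably normalized tensors satisfying the hypothesis form compact sets. As $\varepsilon\to0$, these decrease to the set $\mathcal K$ defined by $\varepsilon=0$. By Theorem 1, it suffices to show that $\mathcal K$ is regular.

### 6.1. Corollary 2

Normalize $\mathrm{scal}=1$. Condition (R1) holds by definition. If (R2) failed, Lemma 10 would give $R(z\wedge x)=0$. After a unitary change of basis of $W$ we may take $z=z_1$. By (R1), the vector $x$ is isotropic. This is impossible for $n=5$. For $n\ge6$ we may take $x=e_5+ie_6$, which contradicts condition 2. ∎

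### 6.2. Corollary 4

Let $E$ be a curvature tensor with $\sec\ge0$. Adding its values on the four planes $(e_1\pm e_3)\wedge(e_2\mp e_4)$ and $(e_1\pm e_4)\wedge(e_2\pm e_3)$ gives the following Berger-type inequality (see [NW, G]):
$$6E_{1234}\le E_{1313}+E_{1414}+E_{2323}+E_{2424}+2E_{1212}+2E_{3434}.\tag{15}$$

Here $\mathcal K=\{\sec\ge1,\ \mathrm{scal}=n^2-n+12\}$. For $R\in\mathcal K$, the tensor $E=R-I$ has $\sec\ge0$ and $\sum_{i<j}E_{ijij}=6$. By (15), $R_{1234}\le2$. Hence $Z_\lambda\ge2(1-\lambda)^2$, which is (R1).

If $Z_1=0$, then $R_{1234}=2$, and (15) forces $E_{1212}+E_{3434}=6$. So $\mathrm{Ric}(E)_{pp}=0$ for $p\ge5$. Since $E$ has nonnegative sectional curvature, $E(x,e_p,x,\cdot)=0$ for all $x$. Polarization and the Bianchi identity give $E(\cdot,e_p,\cdot,\cdot)=0$. Now (14) yields $R^\#(v)=8(n-4)>0$, which is (R2). ∎

### 6.3. Corollary 3

Here $\mathcal K=\{1\le\sec\le4\}$. Berger's inequality $|R_{1234}|\le\frac23(\sec_{\max}-\sec_{\min})\le2$ gives $Z_\lambda\ge2(1-\lambda)^2$, which is (R1).

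Suppose that $Z_1=0$. Define a complex structure on $V$ by $Je_1=e_2$ and $Je_3=e_4$. Every orthonormal frame $(x,Jx,x',Jx')$ of $V$ gives the same $v$ up to a phase, so $Z_1=0$ on each such frame. Hence $\sec(x,x')=1$ and $R(x,Jx,x',Jx')=2$. Applying (15) to $R-I$ then gives $\sec(x,Jx)=4$.

For a unit vector $x\in V$, define a symmetric form and a skew form on $U$ by
$$\Sigma_x(p,q)=R(x,p,x,q)+R(Jx,p,Jx,q)-2\langle p,q\rangle,\qquad A_x(p,q)=R(x,Jx,p,q).$$
Then $0\le\Sigma_x\le6$. For $z=x+iJx=az_1+bz_2$, the Bianchi identity gives
$$R(z,\cdot,\bar z,\cdot)=2+\Sigma_x-iA_x.$$
The left side is an affine function of $\nu=(2\,\mathrm{Re}\,a\bar b,\ 2\,\mathrm{Im}\,a\bar b,\ |a|^2-|b|^2)\in S^2$. We may therefore write
$$\Sigma_x=\Sigma_0+\sum_{j=1}^3\nu_j\Sigma_j,\qquad A_x=A_0+\sum_{j=1}^3\nu_jA_j.$$
Using Frobenius norms, put $\mathsf s=\sum_{j=1}^3|\Sigma_j|^2$ and $\mathsf a=\sum_{j=1}^3|A_j|^2$. Then (14) becomes
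$$\tfrac12R^\#(v)=|2+\Sigma_0|^2-|A_0|^2-\mathsf s+\mathsf a.\tag{16}$$

We derive four inequalities. Each uses the fact that two nonnegative matrices have a product of nonnegative trace, and that this trace vanishes only if their ranges are orthogonal.

Since $0\le\Sigma_0\pm\Sigma_j\le6$, we have $|\Sigma_j|^2\le|\Sigma_0|^2$ and $|\Sigma_0|^2+|\Sigma_j|^2\le6\,\mathrm{tr}\,\Sigma_0$. Summing over $j$ gives
$$d_1:=3|\Sigma_0|^2-\mathsf s\ge0,\qquad d_2:=18\,\mathrm{tr}\,\Sigma_0-3|\Sigma_0|^2-\mathsf s\ge0.$$

For orthonormal $x,x'\in V$ and for $p,q\in U$, the $t^2$ coefficient of $R\big((x+tp)\wedge(x'+tq)\big)$ is
$$R(x,q,x,q)+R(x',p,x',p)+2R(x,p,x',q)-4R(x,q,x',p).$$
It is at least $|p|^2+|q|^2$ if $\sec(x,x')=1$, and at most $4(|p|^2+|q|^2)$ if $\sec(x,x')=4$.

Adding the lower bounds for the pairs $(e_1,e_3)$ and $(e_2,e_4)$ gives
$$(\Sigma_0-\Sigma_3)(p,p)+(\Sigma_0+\Sigma_3)(q,q)-2(\Sigma_1+3A_2)(p,q)\ge0.$$
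If a real block matrix $\left(\begin{smallmatrix}D&L\\L^T&D'\end{smallmatrix}\right)$ is nonnegative, then so is $\left(\begin{smallmatrix}D'&-L^T\\-L&D\end{smallmatrix}\right)$. The trace of their product shows that $\mathrm{tr}(DD')\ge\mathrm{tr}(L^2)$. In our case this reads
$$|\Sigma_1|^2+|\Sigma_3|^2\le|\Sigma_0|^2+9|A_2|^2.$$
Unitary changes of frame realize all rotations of $\nu$, so the cyclic permutations of this inequality also hold. Their sum is
$$d_3:=3|\Sigma_0|^2+9\mathsf a-2\mathsf s\ge0.$$

Adding the upper bounds for the pairs $(x,Jx)$ and $(Jx,-x)$ gives
$$6A_x(p,q)\le(6-\Sigma_x)(p,p)+(6-\Sigma_x)(q,q).$$
Averaging over $x$ shows that the Hermitian matrices $D_\pm=6-\Sigma_0\pm3iA_0$ are nonnegative. Thus
$$d_4:=\mathrm{tr}(D_+D_-)=|6-\Sigma_0|^2-9|A_0|^2\ge0.$$

Expanding (16), we find
$$\tfrac12R^\#(v)=\tfrac{13}{27}d_1+\tfrac8{27}d_2+\tfrac19d_3+\tfrac19d_4.$$
Suppose that this vanishes. From $d_1=0$, the matrices $\Sigma_0\pm\Sigma_3$ have orthogonal ranges. Each is at most $6$, so $\Sigma_0\le3$, and $D_++D_-$ is invertible. From $d_4=0$, the matrices $D_\pm$ have orthogonal ranges. Their ranks therefore add up to $n-4$. They are complex conjugates, so their ranks are equal and $n$ is even. Hence (R2) holds when $n$ is odd. ∎

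### 6.4. Examples that are not PIC

Let $n\ge5$. Extend $J$ by zero on $U$, and let $R_t$ be the curvature tensor with $\sec(x,x')=1+3t\langle Jx,x'\rangle^2$ for orthonormal $x,x'$, as in [G]. It has $\mathrm{scal}=n^2-n+12t$, and $Z_1=4(1-t)$ on the frame $e_1,\dots,e_4$.

By Section 6.2 and convexity, the segment $\{R_t:0\le t\le1\}$ is regular. The same argument shows that $Z_1$ vanishes on this segment only for $t=1$ and only on frames spanning $V$. So the segment satisfies the inequalities of all three corollaries with $\varepsilon=0$, for a suitable $\delta$.

Take $t$ slightly larger than $1$. In normal coordinates on the round sphere $S^n$, add
$$-\tfrac13f(|x|)\,(R_t-I)_{ikjl}\,x^kx^l$$
to the metric. Here $0\le f\le1$ is a logarithmic cutoff that equals $1$ near $0$, has small support, and has $|rf'(r)|+|r^2f''(r)|$ small. The curvature of the new metric is everywhere as close as we wish to the segment from $I$ to $R_t$, and it equals $R_t$ at the origin.

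This metric satisfies the hypotheses of Theorem 1, of Corollaries 2 and 4, and of Corollary 3 when $n$ is odd. It has a negative isotropic curvature at the origin.

## References

* [AM] U. Abresch, W. T. Meyer, *A sphere theorem with a pinching constant below 1/4*, J. Differential Geom. 44 (1996).
* [BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).
* [BW] C. Böhm, B. Wilking, *Manifolds with positive curvature operators are space forms*, Ann. of Math. 167 (2008).
* [B1] S. Brendle, *A general convergence result for the Ricci flow in higher dimensions*, Duke Math. J. 145 (2008).
* [B2] S. Brendle, *Ricci flow with surgery on manifolds with positive isotropic curvature*, Ann. of Math. 190 (2019).
* [BS] S. Brendle, R. Schoen, *Manifolds with 1/4-pinched curvature are space forms*, J. Amer. Math. Soc. 22 (2009).
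* [BT] S. Brendle, R. Tsiamis, *Ricci flow on manifolds with positive isotropic curvature in all dimensions*, arXiv:2610.02325.
* [DLSST] A. Deruelle, M.-C. Lee, F. Schulze, M. Simon, P. Topping, *PIC1 pinched manifolds are flat or compact*, arXiv:2603.22086.
* [G] J. Ge, *Sharp Weitzenböck and PIC2 estimates from sectional-scalar curvature pinching*, arXiv:2607.18216.
* [H1] R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).
* [H2] R. Hamilton, *A compactness property for solutions of the Ricci flow*, Amer. J. Math. 117 (1995).
* [LT] M.-C. Lee, P. Topping, *Manifolds with PIC1 pinched curvature*, Geom. Topol. 29 (2025).
* [NW] L. Ni, B. Wilking, *Manifolds with 1/4-pinched flag curvature*, Geom. Funct. Anal. 20 (2010).
* [P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
* [PT] P. Petersen, T. Tao, *Classification of almost quarter-pinched manifolds*, Proc. Amer. Math. Soc. 137 (2009).
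* [W] B. Wilking, *A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities*, J. Reine Angew. Math. 679 (2013).
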